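\documentclass[12pt]{article} \textwidth=6in \oddsidemargin=0in
\usepackage{amsmath,amssymb}
\begin{document}
\def\be{\begin{equation}} \def\ee{\end{equation}}
\def\bc{\begin{center}} \def\ec{\end{center}} \def\noi{\noindent}
\def\qed{\hfill$\Box$\medskip} \def\iy{\infty}
\def\s{\sigma} \def\ep{\epsilon} \def\La{\Lambda} \def\la{\lambda}
\def\Z{\mathbb Z} \def\M{\mathcal M} \def\cL{\mathcal L} \def\cR{\mathcal R}
\def\lan{\langle} \def\ran{\rangle} \def\re{\operatorname{Re}}

\hfill Claude. Autonomous unpublished manuscript

\bc{\large\bf On the Scaling Function of the 2D Ising Model\\
in a Magnetic Field}\ec

\begin{quote}
\bc\textbf{Abstract}\ec
We study the isotropic 2D Ising model in a small magnetic field $h>0$. We prove that the free energy and the susceptibility are analytic in a complex disc of temperatures about $T_c$ whose radius is of order $h^{8/15}$, and that the nearest zeros of the partition function lie at a distance of this same order. We deduce the scaling hypothesis in the strong form postulated by Griffiths: temperatures above, at and below $T_c$ are described by one scaling function, which is analytic on the whole real line.
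\end{quote}

\bc{\bf I. Introduction}\ec

The partition function of the isotropic 2D Ising model on a torus $\La$, and the free energy, are
\[Z_\La(K,h)=\sum_\s\exp\Big(K\sum_{\{x,y\}}\s_x\s_y+h\sum_x\s_x\Big),\qquad
f(K,h)=\lim_{\La}\frac{\log Z_\La(K,h)}{|\La|}.\]
The first sum in the exponent is over nearest neighbors, $K=\beta J$, and $h$ is $\beta$ times the magnetic field. The magnetization and the susceptibility are $\M=\partial_hf$ and $\beta^{-1}\chi=\partial_h^2f$. The critical coupling is given by $\sinh2K_c=1$, and we write $t=K-K_c$. Onsager's formula \cite{onsager} for zero field gives, with certain constants $a_i$,
\be f(K_c+t,0)=a_0+a_1t+a_2t^2-\frac4\pi\,t^2\log|t|+o(t^2).\label{onsager}\ee
No formula is known for $h>0$.

There are two pictures of the analytic structure near the critical point. The first concerns $h=0$. Guttmann and Enting \cite{GE} and Nickel \cite{nickel} found evidence that $\chi$ has a natural boundary, the unit circle in the variable $k=(\sinh2K)^{-2}$. Tracy and Widom \cite{TW} proved the corresponding statement for the diagonal susceptibility. This circle passes through the critical point and separates the low temperatures from the high ones.

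The second is the scaling hypothesis of B.~Widom \cite{widom}, according to which
\be\M(K_c+t,h)\sim h^{1/15}\,\Psi(t\,h^{-8/15})\qquad(h\to0^+).\label{eos}\ee
Griffiths \cite{griffiths} added the postulate that the scaled equation of state is analytic across the critical isotherm, which means that $\Psi$ is analytic at $0$. The high- and low-temperature scaling functions are then continuations of one another. This is one of the assumptions on which Fonseca and Zamolodchikov \cite{FZ} base their study of the Ising field theory, and it underlies the numerical determinations of the scaling function \cite{FZ,MBBD}. The relation between the two pictures is the subject of Assis \textit{et al.}\ \cite{assis}.

The rigorous results we know of are the following. Palmer and Tracy \cite{PT,palmer} proved that the zero-field correlations have scaling limits, from which a limit in (\ref{eos}) for $t\ne0$ follows without much difficulty. On the critical isotherm Camia, Garban and Newman \cite{CGN} proved that $\M$ is of order $h^{1/15}$, and Camia, Jiang and Newman \cite{CJN} that the correlation length is of order $h^{-8/15}$. For each fixed $h>0$ the free energy is analytic in $K$ (see Ott \cite{ott}, and \cite{DG} for recent related work). But Griffiths' postulate requires a radius of convergence that survives the scaling limit, and to our knowledge it had not been proved.

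In this paper we prove it. Theorem~1, in Section~IV, says that $f$ is analytic for complex $t$ with $|t|<c\,h^{8/15}$, with bounds of the order predicted by scaling. So a field opens a passage through the circle $|k|=1$, of width of order $h^{8/15}$, along which $\chi$ continues analytically from low to high temperatures. Theorem~2, in Section~V, says that
\be f(K_c+t,h)=a_0+a_1t+a_2t^2-\frac{32}{15\pi}\,t^2\log h+h^{16/15}\Big(\Phi(t\,h^{-8/15})+o(1)\Big),\label{scaling}\ee
that (\ref{eos}) holds, and that $\Phi$ and $\Psi$ are analytic on the whole real line. Theorem~3 says that the partition function does have zeros within distance $O(h^{8/15})$ of $K_c$. This is the scaling of zeros predicted by Itzykson, Pearson and Zuber \cite{IPZ}.

The obstacle is that a change of temperature is not a small perturbation at the scale $\xi=h^{-8/15}$ of the correlation length. At the critical point the energy in a square of side $\xi$ has variance of order $\xi^2\log\xi$, so $t$ times the energy is large even when $t\xi$ is a small constant. (Compare the singularity theorem of Garban and Kupiainen \cite{GK}.) We therefore average the perturbation one scale at a time, by conditional expectations, and remove a constant at each step. The logarithm is absorbed in the constants. What remains grows linearly with the scale up to $\xi$, and contracts afterwards.

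The bookkeeping by small and large polymers comes from the renormalization group of Brydges and Yau \cite{BY,brydges}, with the Markov property in place of Gaussian integration. The idea of deriving analyticity from mixing goes back to Dobrushin and Shlosman \cite{DS} and Olivieri and Picco \cite{OP}.

\bc{\bf II. Influence of the boundary}\ec

In Sections II--IV all probability measures have coupling $K_c$, and we put $\xi=h^{-8/15}$. The constants $c,C>0$ may change from line to line. They never depend on $h$ or on the volume.

Distances are taken in the maximum norm, and $Q_r=\{x\in\Z^2:|x|\le r\}$. The Gibbs measure in $Q_r$ with field $h$ and boundary condition $\tau$ is $\mu^\tau_{r,h}$, with expectation $\lan\cdot\ran^\tau_{r,h}$. We write $M(S)=\sum_{x\in S}\s_x$. A circuit of sites may take diagonal steps.

We use the FKG, Griffiths and GHS inequalities and the FK (random cluster) representation, for which see \cite{FV,grimmett}. We also quote four results about the critical model.

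\medskip
\noi(A) \cite{DHN} In the zero-field FK model on $Q_{2r}\setminus Q_r$, with any boundary condition, an open circuit surrounds $Q_r$ with probability at least $c$. The probability that no open path crosses the annulus is also at least $c$.

\noi(B) \cite{DHN} We have $\lan\s_0\ran^+_{r,0}\le Cr^{-1/8}$. In the whole plane, at $h=0$, we have $\lan\s_0\s_x\ran\le C(1+|x|)^{-1/4}$.

\noi(C) \cite{HS} If $v$ is a neighbor of $0$ then $\lan\s_0\s_v\ran^+_{r,0}\le2^{-1/2}+C/r$. The value in the whole plane is $2^{-1/2}$.

\noi(D) \cite{CJN} For every $\ep>0$ there is an $H$ such that the following holds for all large $r$ and $h\ge Hr^{-15/8}$. In the FK model with field $h$ on $Q_{3r}\setminus Q_r$, with free boundary condition, with probability at least $1-\ep$ there is a circuit of sites surrounding $Q_r$, all of which are connected to the ghost vertex. (This is the ``necklace'' estimate on which the proof of exponential decay in \cite{CJN} rests.)
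\medskip

\noi{\bf Lemma 1}. For all boundary conditions $\tau,\tau'$ and every configuration $\omega$ on $Q_r$,
\[\mu^\tau_{2r,0}(\omega)\le C\,\mu^{\tau'}_{2r,0}(\omega).\]

\noi{\bf Proof}. Let $Z(\omega,\tau)$ be the partition function of $Q_{2r}\setminus Q_r$ with inner boundary condition $\omega$ and outer boundary condition $\tau$. The ratio $\mu^\tau_{2r,0}(\omega)/\mu^-_{2r,0}(\omega)$ is proportional to $\rho(\omega)=Z(\omega,\tau)/Z(\omega,-)$, which increases with $\omega$ by FKG. So the ratio lies between $\rho(-)/\rho(+)$ and $\rho(+)/\rho(-)$. Also $Z(+,\tau)/Z(-,\tau)$ increases with $\tau$, and therefore
\[\frac{\rho(+)}{\rho(-)}\le\frac{Z(+,+)\,Z(-,-)}{Z(-,+)\,Z(+,-)}=\Big(\frac{Z(+,+)}{Z(+,-)}\Big)^2.\]
Now $Z(+,-)/Z(+,+)$ is the probability, in the wired FK model, that no open path crosses the annulus. By (A) it is at least $c$.\qed

For $r\le s$ define
\[\theta(r,s)=\max\big|\mu^\tau_{s,h}(E)-\mu^{\tau'}_{s,h}(E)\big|,\]
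the maximum taken over $\tau$, $\tau'$ and the events $E$ depending on the spins in $Q_r$. By the Markov property $\theta(r,s)$ decreases with $s$.

\medskip
\noi{\bf Lemma 2}. (i) There is an $\alpha>0$ such that $\theta(r,s)\le C(r/s)^\alpha$ for all $h\ge0$.

\noi(ii) For every $\ep>0$ there is an $R\ge1$ such that $\theta(r,6r)\le\ep$ whenever $0<h\le1$ and $r\ge R\xi$.

\medskip
\noi{\bf Proof}. Let $p(r,s)$ be the probability under $\mu^-_{s,h}$ that no circuit of plus spins in $Q_s\setminus Q_r$ surrounds $Q_r$. We first recall why $\theta(r,s)\le2p(r,s)$.

Couple $\mu^-_{s,h}$ and $\mu^\tau_{s,h}$ monotonically, one site at a time. At each step reveal a site adjacent to the boundary, or to a revealed site at which the lower configuration is minus. When no such site remains, the unrevealed region has plus boundary condition in both configurations, and we fill it in identically. If the lower configuration has a plus circuit surrounding $Q_r$, then $Q_r$ lies in this region. The inequality follows.

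For (i), consider the FK representation of $\mu^-_{4u,0}$. By (A), with probability at least $c^2$ there is an open circuit in $Q_{2u}\setminus Q_u$ surrounding $Q_u$ and no open crossing of $Q_{4u}\setminus Q_{2u}$. The spins on the circuit are then plus with probability $1/2$. By FKG the resulting lower bound for the probability of a plus circuit holds for every boundary condition and every $h\ge0$. Apply it with $u=4^ir$, conditioning successively from the outside inwards. This gives $p(r,s)\le C(r/s)^\alpha$.

For (ii), let $\nu^\pm$ be the measures in $Q_{6r}$ with $\pm$ boundary condition and with the field $h$ acting only in $Q_{3r}$. The FK representation of $\nu^+$ dominates the measure in (D), and sites connected to the ghost have plus spin. So under $\nu^+$ the probability that there is no plus circuit in $Q_{3r}\setminus Q_r$ surrounding $Q_r$ is as small as we like once $r/\xi$ is large. The measures $\nu^\pm$ are obtained from $\mu^\pm_{6r,0}$ by inserting the same weight $e^{hM(Q_{3r})}$. Hence by Lemma~1 we have $\nu^-\le C^2\nu^+$ on events in $Q_{3r}$. Finally, by FKG, restoring the field outside $Q_{3r}$ only makes a plus circuit more likely.\qed

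The exponent $\alpha$ is not sharp, and need not be. We need sharp estimates only for the spin and the energy.

\medskip
\noi{\bf Lemma 3}. If $1\le r\le\xi$ and $v$ is a neighbor of $0$, then for every $\tau$
\[\big|\lan\s_0\ran^\tau_{r,h}\big|\le Cr^{-1/8},\qquad\big|\lan\s_0\s_v\ran^\tau_{r,h}-2^{-1/2}\big|\le Cr^{-1}.\]

\noi{\bf Proof}. Let $F=\s_0$ and $a=1/8$, or $F=\s_0\s_v-2^{-1/2}$ and $a=1$. We first show that in zero field
\be\big|\lan F\ran^\tau_{s,0}\big|\le Cs^{-a}\qquad\text{for all }s\ge1\text{ and all }\tau.\label{zero}\ee
For the spin this is FKG and (B). For the energy, put $G(\tau)=\lan F\ran^\tau_{s,0}$, a function of the spins in $Q_{s+1}$. By Griffiths' comparison inequality and (C) we have $G(\tau)\le G(+)\le C/s$. In the whole-plane measure $G$ has mean zero, so $|G|$ has mean at most $2C/s$. By Lemma~1 the mean of $|G|$ under any $\mu^\tau_{2s+2,0}$ is then $O(1/s)$. With the Markov property this gives (\ref{zero}).

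Next, for $S\subset Q_s$, $b\ge0$ and any $\tau$,
\be\log\big\lan e^{\pm bM(S)}\big\ran^\tau_{s,0}\le C\,\big(b\,s^{15/8}+b^2s^{15/4}\big).\label{moment}\ee
By FKG and symmetry it suffices to take the plus sign and $\tau=+$. The first derivative in $b$ at $b=0$ is $O(s^{15/8})$ by (B). By GHS and (B) the second derivative is $O(s^{15/4})$ for all $b\ge0$. This proves (\ref{moment}).

In the rest of the proof expectations and $L^p$ norms refer to $\mu^\tau_{r,0}$. By (\ref{moment}) and the Markov property, if $S\subset Q_s$ and $s\le r\le\xi$, then
\[\|M(S)\|_3\le Cs^{15/8},\qquad\|e^{h|M(S)|}\|_3\le C.\]
Put $W=e^{hM(Q_r)}$ and $W_s=e^{hM(Q_r\setminus Q_s)}$, so that $W_s=1$ for $s\ge r$. H\"older's inequality gives
\[\|W-W_1\|_1\le Ch,\qquad\|W_s-W_{2s}\|_1\le Ch\,s^{15/8}.\]
Write $W=1+(W-W_1)+\sum_s(W_s-W_{2s})$, where $s$ runs over the powers of 2 less than $r$. Since $W_s-W_{2s}$ depends only on the spins outside $Q_s$, we may condition on these spins and use (\ref{zero}). We obtain
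\[|\lan FW\ran|\le Cr^{-a}+Ch+Ch\sum_ss^{15/8-a}\le Cr^{-a},\]
because $hr^{15/8}\le1$. Also $\lan W\ran\ge c$ by Jensen's inequality, and $\lan F\ran^\tau_{r,h}=\lan FW\ran/\lan W\ran$.\qed

\bc{\bf III. Change of scale}\ec

By Lemma 2(i) we can fix an integer $L\ge432$, divisible by 4, such that
\be\theta(18r,Lr/4)\le1/4\qquad\text{for all }r\ge1,\ h\ge0.\label{L}\ee
We put $A=8L^2$ and $r_j=L^j$. From now until the end of Section~IV, $\La$ is the torus of side $L^N$, and $\lan\cdot\ran$ is the expectation in its Gibbs measure with parameters $(K_c,h)$.

For $0\le j\le N$, partition $\La$ into squares of side $r_j$, the {\it $j$-blocks}, each of which is a union of $(j-1)$-blocks when $j\ge1$. Two $j$-blocks are {\it near} if their distance in the lattice of $j$-blocks is at most 2. So a block is near at most 25 blocks, itself included. A {\it $j$-polymer} $X$ is a nonempty set of $j$-blocks that is connected for this relation, and $|X|$ is the number of its blocks. Two polymers {\it touch} if their union is a polymer.

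Let $X^*$ be the set of sites at distance at most $r_j$ from $X$, and $X^\circ$ the set at distance less than $r_j$. Let $E_X$ be the conditional expectation given the spins outside $X^\circ$. Two facts will be used:
\begin{itemize}
\item if $F$ depends only on the spins in $X^\circ$, then $E_XF$ depends only on those in $X^*$;
\item if $X$ and $Y$ do not touch, then $X^\circ$ and $Y^*$ are disjoint.
\end{itemize}

For $j<N$ let $\bar X$ be the set of $(j+1)$-blocks that meet $X$. This is a $(j+1)$-polymer, $X^*\subset(\bar X)^\circ$, and
\be|\bar X|\le|X|,\qquad|\bar X|\le4+|X|/2.\label{closure}\ee
For the second inequality, go around a spanning tree of $X$. This lists its blocks in a sequence of length $2|X|-1$ in which consecutive blocks are near. Cut the sequence into at most $1+|X|/8$ pieces of length at most 16. Each piece meets at most four $(j+1)$-blocks.

A {\it $j$-potential} $\phi$ assigns to each $j$-polymer $X$ a complex function $\phi(X)$ of the spins in $X^*$. It is {\it centered} if $\lan\phi(X)\ran=0$ for all $X$. We put
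\[\Sigma\phi=\sum_X\phi(X),\qquad\|\phi\|=\max_B\sum_{X\ni B}A^{|X|}\,\|\phi(X)\|_\iy,\]
where $B$ runs over the $j$-blocks. Define a linear map from $j$-potentials to $(j+1)$-potentials by
\[(\cL\phi)(Y)=\sum_{X:\,\bar X=Y}E_Y\,\phi(X).\]
It takes centered potentials to centered potentials.

\medskip
\noi{\bf Proposition}. There are constants $\ep_1,C_1>0$, depending only on $L$, with the following property. To each centered $j$-potential $\phi$ with $j<N$ and $\|\phi\|<\ep_1$ there correspond a centered $(j+1)$-potential $\cR\phi$ and a number $\kappa(\phi)$, both holomorphic in $\phi$, such that
\be\lan e^{\Sigma\phi}\ran=e^{|\La|\,\kappa(\phi)}\,\lan e^{\Sigma\cR\phi}\ran,\label{step}\ee
\be\|\cR\phi-\cL\phi\|\le C_1\|\phi\|^2,\qquad|\kappa(\phi)|\le C_1\,r_j^{-2}\,\|\phi\|^2.\label{quadratic}\ee
If $j+1=N$ then $\cR\phi=0$.

\medskip
\noi{\bf Proof}. Here $Y$ and $U$ denote $(j+1)$-polymers and $B$ a $(j+1)$-block. Put
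\[g(Y)=\exp\Big(\sum_{X:\,\bar X=Y}\phi(X)\Big)-1,\qquad
\delta=\max_B\sum_{Y\ni B}(e^2A)^{|Y|}\,\|g(Y)\|_\iy.\]
Since $A\ge e^2$, (\ref{closure}) gives $(e^2A)^{|\bar X|}\le(e^2A)^4A^{|X|}$. So $\delta\le2L^2(e^2A)^4\|\phi\|$ when $\|\phi\|$ is small, and we may assume that $\delta\le1/25$.

Expand $e^{\Sigma\phi}=\prod_Y(1+g(Y))$. In each term, group the polymers according to the components of their union. This gives
\[e^{\Sigma\phi}=\sum_{\{U_i\}}\prod_iF(U_i),\qquad
F(U)=\sum_{\mathcal Y}\prod_{Y\in\mathcal Y}g(Y).\]
The first sum is over sets of mutually nontouching polymers, the empty set included. The second is over sets $\mathcal Y$ of polymers whose union is $U$. The function $F(U)$ depends only on the spins in $U^\circ$. We claim that
\be\sum_{U\ni B}(eA)^{|U|}\,\|F(U)\|_\iy\le\delta.\label{Fbound}\ee

Put $a(Y)=(eA)^{|Y|}\|g(Y)\|_\iy$. Let $T_d(Y_0)$ be the sum of $\prod a(Y)$ over trees of distinct polymers, with root $Y_0$ and depth at most $d$, in which each polymer touches its parent. If $T_d(Y)\le a(Y)e^{|Y|}$ for all $Y$, as is true for $d=0$, then
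\[T_{d+1}(Y_0)\le a(Y_0)\prod_{Y\text{ touches }Y_0}(1+T_d(Y))\le a(Y_0)\,e^{25\delta|Y_0|}\le a(Y_0)\,e^{|Y_0|}.\]
So this bound holds for all $d$. Each $\mathcal Y$ that contributes to (\ref{Fbound}) is the vertex set of such a tree whose root contains $B$, and $|U|\le\sum_{Y\in\mathcal Y}|Y|$. This proves (\ref{Fbound}).

Now put $G(U)=E_UF(U)$. These functions also satisfy (\ref{Fbound}). In $\lan\prod_iF(U_i)\ran$ we may replace the $F(U_i)$ by the $G(U_i)$, one at a time, because the other factors never depend on the spins in $U_i^\circ$. Thus
\be\lan e^{\Sigma\phi}\ran=\Big\lan\sum_{\{U_i\}}\prod_iG(U_i)\Big\ran.\label{gas}\ee

For each spin configuration the sum on the right is the partition function of a gas of polymers. We use the cluster expansion in the following form (\cite{KP}, \cite[Thm.~5.4]{FV}). Suppose that $|G(U)|\le b(U)$ and that $\sum_{U\text{ touches }U_0}b(U)e^{|U|}\le|U_0|$ for all $U_0$. Then the partition function is the exponential of
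\be\sum_{n\ge1}\ \sum_{U_1,\ldots,U_n}\varphi(U_1,\ldots,U_n)\prod_iG(U_i).\label{cluster}\ee
The coefficients $\varphi$ are symmetric, equal 1 for $n=1$, vanish unless $\bigcup U_i$ is a polymer, and satisfy
\[\sum_{n\ge1}n\sum_{U_2,\ldots,U_n}|\varphi(U_1,\ldots,U_n)|\prod_{i\ge2}b(U_i)\le e^{|U_1|}.\]
By (\ref{Fbound}) and $25\delta\le1$ this applies with $b(U)=A^{|U|}\|G(U)\|_\iy$.

Let $\phi'(Y)$ be the sum of the terms of (\ref{cluster}) with $\bigcup U_i=Y$. It depends only on the spins in $Y^*$, and
\[\sum_{Y\ni B}A^{|Y|}\,\|\phi'(Y)\|_\iy\le\sum_{U_1\ni B}b(U_1)\,e^{|U_1|}\le\delta.\]
So $\phi\mapsto\phi'$ is a holomorphic map, bounded by 1 on a ball whose radius depends only on $L$. It vanishes at $0$, and its derivative there is $\cL$. By Cauchy's estimate, $\|\phi'-\cL\phi\|\le C\|\phi\|^2$ on a smaller ball. Define
\[(\cR\phi)(Y)=\phi'(Y)-\lan\phi'(Y)\ran,\qquad\kappa(\phi)=|\La|^{-1}\sum_Y\lan\phi'(Y)\ran.\]
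Then (\ref{step}) follows from (\ref{gas}). Since $\cL\phi$ is centered and there are $|\La|/r_{j+1}^2$ blocks $B$, we also obtain (\ref{quadratic}). If $j+1=N$ then $U^\circ=\La$, so $G(U)$ is constant and $\cR\phi=0$.\qed

\noi{\bf Lemma 4}. For a centered $j$-potential $\phi$ with $j<N$,
\[\|\cL\phi\|\le L^2\,\max\big(A^{-1},\ 2\,\theta(18r_j,\,r_{j+1}/4)\big)\,\|\phi\|.\]

\noi{\bf Proof}. A $(j+1)$-block contains $L^2$ $j$-blocks. So it suffices to show that $A^{|\bar X|}\|E_{\bar X}\phi(X)\|_\iy$ is at most the stated maximum times $A^{|X|}\|\phi(X)\|_\iy$.

If $|X|\ge10$ then $|\bar X|\le|X|-1$ by (\ref{closure}), and we gain the factor $A^{-1}$.

If $|X|\le9$, choose a site $x$ in $X$. Then $X^*\subset x+Q_{18r_j}$, and the square $x+Q_{r_{j+1}/4}$ lies in $(\bar X)^\circ$. Both $E_{\bar X}\phi(X)$ and $\lan\phi(X)\ran=0$ are averages of expectations of $\phi(X)$ in the latter square, with various boundary conditions. So they differ by at most $2\theta(18r_j,r_{j+1}/4)\,\|\phi(X)\|_\iy$. It remains to use $|\bar X|\le|X|$.\qed

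\bc{\bf IV. Zero-free region}\ec

\noi{\bf Theorem 1}. There are constants $c_0,C_0>0$ such that the following holds for $0<h\le1$. On the polydisc
\[|z|<c_0\,h^{8/15},\qquad|w|<c_0\,h,\]
none of the partition functions $Z_\La(K_c+z,h+w)$ of the tori of side $L^N$ vanishes. The free energy $f(K_c+z,h+w)$ extends holomorphically to this polydisc, and differs there from its Taylor polynomial of degree two by at most $C_0\,h^{16/15}$.

\medskip
For the proof we iterate the Proposition. By Lemma 2(ii) we can fix $R\ge1$ such that $\theta(18r,Lr/4)\le1/(8L^2)$ for $r\ge R\xi$. Let $J$ be the least integer with $r_J\ge R\xi$, so that $r_J\le LR\xi$. By (\ref{L}) and Lemma~4, on centered $j$-potentials,
\be\|\cL\|\le L^2/2\quad\text{for all }j,\qquad\|\cL\|\le1/4\quad\text{for }j\ge J.\label{Lnorm}\ee

Put
\[V_x=z\,(\s_x\s_{x+(1,0)}+\s_x\s_{x+(0,1)})+w\,\s_x,\qquad\la=\max(|z|\,\xi,\ |w|\,\xi^{15/8}).\]
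Let $\phi_0$ be the centered $0$-potential that equals $V_x-\lan V_x\ran$ on the polymer $\{x\}$ and vanishes on larger polymers. As long as $j<N$ and $\|\phi_j\|<\ep_1$, define $\phi_{j+1}=\cR\phi_j$ and $\kappa_j=\kappa(\phi_j)$. By (\ref{step}),
\be\frac{Z_\La(K_c+z,h+w)}{Z_\La(K_c,h)}=\exp\Big\{|\La|\Big(\lan V_0\ran+\sum_{i<j}\kappa_i\Big)\Big\}\ \lan e^{\Sigma\phi_j}\ran.\label{iterate}\ee

\noi{\bf Lemma 5}. There is a constant $c_1>0$ such that the following holds with $\la_j=c_1\xi/r_{\min(j,J)}$. On the polydisc $\la<\la_j$ the potentials $\phi_0,\ldots,\phi_j$ are defined, are holomorphic in $(z,w)$, and have norms less than $\ep_1$. In particular, for $j<N$ the function $\kappa_j$ is holomorphic there and $|\kappa_j|\le Cr_j^{-2}$.

\medskip
\noi{\bf Proof}. We first estimate the linear approximation $\cL^j\phi_0$. It vanishes except on single blocks. The sets $B^\circ$ increase as we pass from a block to the larger block containing it. So for $j\ge1$ the tower property of conditional expectations gives
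\[(\cL^j\phi_0)(B)=\sum_{x\in B}\big(E_BV_x-\lan V_x\ran\big).\]
Let $r$ be the integer part of $\min(r_j/4,\xi)$. For $x\in B$ the square $x+Q_r$ lies in $B^\circ$, and $r\ge c\,r_j$ when $j\le J$. By Lemma~3 each summand is $O(|z|r_j^{-1}+|w|r_j^{-1/8})$. Therefore, for $j\le J$,
\[\|\cL^j\phi_0\|\le C\,\big(|z|\,r_j+|w|\,r_j^{15/8}\big)\le u_j,\qquad u_j:=C_2\,\la\,r_j/\xi,\]
with some constant $C_2$. We used $r_j\le LR\xi$, and the case $j=0$ is immediate.

Put $\ep_2=\min(\ep_1/2,\,1/(8C_1))$ and $c_1=\ep_2/C_2$. For $j\le J$ the condition $\la<\la_j$ says that $u_j<\ep_2$. We show by induction that it implies
\be\|\phi_j-\cL^j\phi_0\|\le C_1u_j^2.\label{induction}\ee
This is trivial for $j=0$. If it holds for $j$, then $\|\phi_j\|\le2u_j<\ep_1$. So by (\ref{quadratic}) and (\ref{Lnorm}),
\[\|\phi_{j+1}-\cL^{j+1}\phi_0\|\le\frac{L^2}2\,C_1u_j^2+4C_1u_j^2\le C_1L^2u_j^2=C_1u_{j+1}^2.\]
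This proves (\ref{induction}), and the lemma for $j\le J$.

If $\la<\la_J$ then $\|\phi_J\|<2\ep_2\le1/(4C_1)$. For $j\ge J$ we then have, inductively,
\[\|\phi_{j+1}\|\le\tfrac14\|\phi_j\|+C_1\|\phi_j\|^2\le\tfrac12\|\phi_j\|.\]
The bound on $\kappa_j$ comes from (\ref{quadratic}).\qed

\noi{\bf Proof of Theorem 1}. Take $c_0=c_1/(2LR)$. The polydisc of the theorem is $\la<c_0$, and $2c_0\le\la_j$ for all $j$. So (\ref{iterate}) holds with $j=N$. Since $\phi_N=0$, the partition function does not vanish, and
\[|\La|^{-1}\log Z_\La(K_c+z,h+w)=|\La|^{-1}\log Z_\La(K_c,h)+\lan V_0\ran+\sum_{j<N}\kappa_j(z,w).\]
The right side is holomorphic and is bounded uniformly in $N$. It converges to $f$ for real $(z,w)$, so by Vitali's theorem it converges on the polydisc.

The term $\lan V_0\ran$ is linear in $(z,w)$. The function $\kappa_j$ is bounded by $Cr_j^{-2}$ on the larger polydisc $\la<\la_j$. So by Cauchy's estimate, for $\la<c_0$ it differs from its Taylor polynomial of degree two by at most
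\[Cr_j^{-2}\,(c_0/\la_j)^3\le Cr_j^{-2}\min(1,r_j/\xi)^3.\]
The sum of these bounds over $j$ is $O(\xi^{-2})=O(h^{16/15})$.\qed

\bc{\bf V. Scaling function}\ec

With $t=\eta\,h^{8/15}$, put
\[\Phi_h(\eta)=h^{-16/15}\Big(f(K_c+t,h)-a_0-a_1t-a_2t^2+\frac{32}{15\pi}\,t^2\log h\Big).\]

\noi{\bf Theorem 2}. There is a function $\Phi$, holomorphic on the union of the disc $|\eta|<c_0$ and the two sectors $|\arg(\pm\eta)|<4\pi/15$, such that $\Phi_h\to\Phi$ as $h\to0^+$. The convergence is uniform on compact subsets of the real line and of the disc. If
\[\Psi(\eta)=\frac{16}{15}\,\Phi(\eta)-\frac8{15}\,\eta\,\Phi'(\eta)-\frac{32}{15\pi}\,\eta^2,\]
then at $(K_c+\eta h^{8/15},h)$, uniformly for bounded real $\eta$,
\[h^{-1/15}\M\to\Psi(\eta),\qquad h^{14/15}\,\beta^{-1}\chi\to\frac1{15}\,\big(\Psi(\eta)-8\eta\,\Psi'(\eta)\big).\]

We shall obtain the limit directly only above $T_c$. Theorem~1 will carry it across the critical isotherm, and the Lee--Yang theorem will do the rest. For real $t\ne0$ define
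\[g_t(\zeta)=t^{-2}\,\big(f(K_c+t,\ \zeta\,|t|^{15/8})-f(K_c+t,0)\big).\]
By (\ref{onsager}), for bounded real $\eta\ne0$ and $t=\eta h^{8/15}$,
\be\Phi_h(\eta)=\eta^2\Big(g_t(|\eta|^{-15/8})-\frac4\pi\log|\eta|\Big)+o(1),\label{link}\ee
uniformly as $h\to0$.

\medskip
\noi{\bf Lemma 6}. For each $\zeta>0$ the limit $g_-(\zeta)=\lim_{t\to0^-}g_t(\zeta)$ exists, and $0\le g_-(\zeta)\le C\zeta^2$.

\medskip
\noi{\bf Proof}. Let $\lan\cdot\ran_t$ be the zero-field state in the whole plane at $K_c+t$, where $t<0$ is small. We quote the theorem of Palmer and Tracy \cite{PT,palmer}. It says that for each $n$, and almost every $(x_1,\ldots,x_{2n})$ in $(\mathbb R^2)^{2n}$,
\be|t|^{-n/4}\,\big\lan\s_{[x_1/|t|]}\cdots\s_{[x_{2n}/|t|]}\big\ran_t\label{PT}\ee
has a limit as $t\to0^-$. The brackets denote integer parts.

We also use the bound
\be\lan\s_0\s_y\ran_t\le C\,(1+|y|)^{-1/4}\,e^{-c|t||y|}.\label{twopoint}\ee
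For $y$ on an axis it follows from (B), Griffiths' inequality and the spectral representation, since the gap of the transfer matrix is at least $c|t|$ \cite{onsager}. The inequality of Messager and Miracle-Sol\'e \cite{MM} extends it to all $y$.

Let $h=\zeta|t|^{15/8}$, and let $S$ be a square of side $m=\lceil\ell/|t|\rceil$, where $\ell$ is fixed. Tile a large square by translates $S_i$ of $S$, and put
\[\Gamma(b)=\log\big\lan e^{\sum_ib_iM(S_i)}\big\ran_t.\]
When all $b_i\ge0$, FKG and GHS give $0\le\partial_i\partial_l\Gamma\le\lan M(S_i)M(S_l)\ran_t$. Integrate these inequalities for $i\ne l$ from $b=0$ to $b=(h,\ldots,h)$, divide by the area, and let the large square tend to the plane. We obtain
\[0\le f(K_c+t,h)-f(K_c+t,0)-\frac{\log\lan e^{hM(S)}\ran_t}{m^2}
\le\frac{h^2}{2m^2}\sum_{x\in S,\ y\notin S}\lan\s_x\s_y\ran_t.\]
By (\ref{twopoint}) the right side is at most $Ch^2|t|^{-11/4}/m$. Thus
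\be0\le g_t(\zeta)-\frac{\log\lan e^{hM(S)}\ran_t}{(mt)^2}\le\frac{C\zeta^2}\ell.\label{finite}\ee

By Newman's inequality \cite{newman}, a correlation of $2n$ spins is at most the sum, over pairings, of the products of two-point functions. So (\ref{PT}) is bounded by the sum over pairings of $C^n\prod|x_i-x_l|^{-1/4}$, which is locally integrable. By dominated convergence all moments of $|t|^{15/8}M(S)$ converge as $t\to0^-$. By the same inequality they are at most the moments of a Gaussian variable of bounded variance. Hence $\lan e^{hM(S)}\ran_t$ converges, to a limit that is at least 1. Since $\ell$ is arbitrary, (\ref{finite}) shows that $g_t(\zeta)$ converges.

Finally, GHS and (\ref{twopoint}) give $0\le\partial_h^2f\le C|t|^{-7/4}$, and $\partial_hf=0$ at $h=0$. So $0\le g_t(\zeta)\le C\zeta^2$.\qed

\noi{\bf Lemma 7}. Let $u_n$ be holomorphic in the half-plane $\re\zeta>0$ and real on the positive axis, with $\re u_n'\ge0$. If $u_n$ converges at each point of some interval of the positive axis, then it converges locally uniformly in the half-plane.

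\medskip
\noi{\bf Proof}. By the mean value theorem $u_n'(\zeta_n)$ is bounded, for some $\zeta_n$ in a fixed compact subinterval. Since $\re u_n'\ge0$, the Schwarz--Pick lemma shows that the $u_n'$ are locally bounded. Then so are the $u_n$, and Vitali's theorem applies.\qed

By the Lee--Yang theorem \cite{LY}, for real $K>0$ the function $f(K,h)$ extends holomorphically to $\re h>0$, and $\re\partial_hf\ge0$ there. So Lemma~7 applies to the $g_t$.

\medskip
\noi{\bf Proof of Theorem 2}. By Lemmas 6 and 7, as $t\to0^-$ the $g_t$ converge locally uniformly in $\re\zeta>0$ to a holomorphic function $g_-$. By (\ref{link}), $\Phi_h(\eta)$ converges for every $\eta<0$.

By Theorem~1, on the disc $|\eta|<c_0$ the function $\Phi_h$ is holomorphic, and is the sum of a polynomial of degree at most two and a function bounded by $C_0$. Convergence at three negative points shows that the coefficients of the polynomial stay bounded as $h\to0$. So the $\Phi_h$ are uniformly bounded on the disc. By Vitali's theorem they converge there, locally uniformly, to a holomorphic function $\Phi$.

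In particular $\Phi_h(\eta)$ converges for $0<\eta<c_0$. By (\ref{link}) this says that $g_t(\zeta)$ converges as $t\to0^+$ for all $\zeta>c_0^{-15/8}$. By Lemma~7 it converges locally uniformly in $\re\zeta>0$, to a holomorphic function $g_+$.

Using (\ref{link}) once more, we see that $\Phi_h$ converges locally uniformly on the whole real line, and that for $\pm\eta>0$ the limit is
\be\Phi(\eta)=\eta^2\Big(g_\pm\big((\pm\eta)^{-15/8}\big)-\frac4\pi\log(\pm\eta)\Big).\label{Phi}\ee
The right side is holomorphic in the sector $|\arg(\pm\eta)|<4\pi/15$. It agrees on a real interval with the function found in the disc, and so continues it. This proves the first part.

For the second part let $h\to0$, let $\eta_h\to\eta$ be real, and put $t=\eta_hh^{8/15}$. By the first part, for each $y>0$,
\[h^{-16/15}\big(f(K_c+t,yh)-f(K_c+t,h)\big)\to y^{16/15}\,\Phi(\eta\,y^{-8/15})-\Phi(\eta)-\frac{32}{15\pi}\,\eta^2\log y.\]
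By Lemma~7 the left side converges locally uniformly in $\re y>0$, so we may differentiate in $y$. The derivative of the right side is $y^{1/15}\,\Psi(\eta\,y^{-8/15})$. The first and second derivatives at $y=1$ give the two stated limits.\qed

It remains to show that the exponent $8/15$ in Theorem~1 is exact.

\medskip
\noi{\bf Theorem 3}. There is a constant $D$ such that, for all small $h>0$ and all $N$ sufficiently large (depending on $h$), the function $z\mapsto Z_\La(K_c+z,h)$ for the torus of side $L^N$ has a zero in the disc $|z|<D\,h^{8/15}$.

\medskip
\noi{\bf Proof}. By (\ref{Phi}) and Lemma~6, $\Phi(\eta)\sim-(4/\pi)\,\eta^2\log|\eta|$ as $\eta\to-\iy$. So $\Phi$ is not a polynomial, and we can fix an $n\ge3$ with $\Phi^{(n)}(0)\ne0$. By Theorem~2,
\be\partial_K^nf(K_c,h)=\xi^{n-2}\,\big(\Phi^{(n)}(0)+o(1)\big)\qquad(h\to0).\label{derivative}\ee

Fix $D>c_1$ and let $h$ be small. Suppose that for infinitely many $N$ there is no zero in $|z|<D/\xi$. In the notation of Lemma~5, let $j$ be the largest integer with $\la_j\ge D$. Then $j<J$ and $r_j\le c_1\xi/D<Lr_j$. Take $w=0$. For these $N$, when they are large, the function
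\[q(z)=|\La|^{-1}\log\frac{Z_\La(K_c+z,h)}{Z_\La(K_c,h)}-\lan V_0\ran-\sum_{i<j}\kappa_i(z)\]
is holomorphic in $|z|<D/\xi$ and vanishes at $0$. By (\ref{iterate}),
\[\re q(z)=|\La|^{-1}\log\big|\lan e^{\Sigma\phi_j}\ran\big|\le\ep_1\,r_j^{-2}.\]
The Borel--Carath\'eodory inequality gives
\[|q^{(n)}(0)|\le Cr_j^{-2}(\xi/D)^n\le C\,(\xi/D)^{n-2}.\]
Lemma~5 and Cauchy's estimate give $|\kappa_i^{(n)}(0)|\le Cr_i^{n-2}$, and the sum of these over $i<j$ is also at most $C(\xi/D)^{n-2}$. Here $C$ does not depend on $D$. Letting $N\to\iy$ we find that $|\partial_K^nf(K_c,h)|\le C(\xi/D)^{n-2}$. If $D$ is large enough this contradicts (\ref{derivative}).\qed

\noi{\bf Remark 1}. Theorem~2 gives the asymptotics of all temperature derivatives on the critical isotherm. Formula (\ref{derivative}) holds for every $n\ge3$, and for the specific heat we have
\[\partial_K^2f(K_c,h)=-\frac{64}{15\pi}\log h+2a_2+\Phi''(0)+o(1).\]

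\noi{\bf Remark 2}. Fonseca and Zamolodchikov \cite{FZ} conjecture that the scaling function continues to a much larger complex domain, bounded only by the Yang--Lee cuts. That conjecture is not proved here.

\begin{thebibliography}{99}\small

\bibitem{assis} M.~Assis, J.~L.~Jacobsen, I.~Jensen, J.-M.~Maillard and B.~M.~McCoy, Analyticity of the Ising susceptibility: an interpretation, J. Phys. A {\bf 50} (2017), 365203.

\bibitem{brydges} D.~C.~Brydges, Lectures on the renormalisation group, in {\it Statistical Mechanics}, IAS/Park City Math. Ser. {\bf 16}, Amer. Math. Soc., 2009.

\bibitem{BY} D.~C.~Brydges and H.-T.~Yau, Grad $\phi$ perturbations of massless Gaussian fields, Commun. Math. Phys. {\bf 129} (1990), 351--392.

\bibitem{CGN} F.~Camia, C.~Garban and C.~M.~Newman, The Ising magnetization exponent on $\Z^2$ is $1/15$, Probab. Theory Related Fields {\bf 160} (2014), 175--187.

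\bibitem{CJN} F.~Camia, J.~Jiang and C.~M.~Newman, Exponential decay for the near-critical scaling limit of the planar Ising model, Comm. Pure Appl. Math. {\bf 73} (2020), 1371--1405.

\bibitem{DG} L.~D'Alimonte and L.~Gassmann, Uniform analyticity of local observables in FK-percolation and analyticity of the Ising spontaneous magnetisation, arXiv:2604.18558.

\bibitem{DS} R.~L.~Dobrushin and S.~B.~Shlosman, Completely analytical interactions: constructive description, J. Stat. Phys. {\bf 46} (1987), 983--1014.

\bibitem{DHN} H.~Duminil-Copin, C.~Hongler and P.~Nolin, Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model, Comm. Pure Appl. Math. {\bf 64} (2011), 1165--1198.

\bibitem{FZ} P.~Fonseca and A.~Zamolodchikov, Ising field theory in a magnetic field: analytic properties of the free energy, J. Stat. Phys. {\bf 110} (2003), 527--590.

\bibitem{FV} S.~Friedli and Y.~Velenik, {\it Statistical Mechanics of Lattice Systems}, Cambridge Univ. Press, 2017.

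\bibitem{GK} C.~Garban and A.~Kupiainen, Energy field of critical Ising model and examples of singular fields in QFT, preprint, 2025.

\bibitem{griffiths} R.~B.~Griffiths, Thermodynamic functions for fluids and ferromagnets near the critical point, Phys. Rev. {\bf 158} (1967), 176--187.

\bibitem{grimmett} G.~Grimmett, {\it The Random-Cluster Model}, Springer, 2006.

\bibitem{GE} A.~J.~Guttmann and I.~G.~Enting, Solvability of some statistical mechanical systems, Phys. Rev. Lett. {\bf 76} (1996), 344--347.

\bibitem{HS} C.~Hongler and S.~Smirnov, The energy density in the planar Ising model, Acta Math. {\bf 211} (2013), 191--225.

\bibitem{IPZ} C.~Itzykson, R.~B.~Pearson and J.-B.~Zuber, Distribution of zeros in Ising and gauge models, Nucl. Phys. B {\bf 220} (1983), 415--433.

\bibitem{KP} R.~Koteck\'y and D.~Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. {\bf 103} (1986), 491--498.

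\bibitem{LY} T.~D.~Lee and C.~N.~Yang, Statistical theory of equations of state and phase transitions II, Phys. Rev. {\bf 87} (1952), 410--419.

\bibitem{MBBD} V.~V.~Mangazeev, M.~T.~Batchelor, V.~V.~Bazhanov and M.~Yu.~Dudalev, Variational approach to the scaling function of the 2D Ising model in a magnetic field, J. Phys. A {\bf 42} (2009), 042005.

\bibitem{MM} A.~Messager and S.~Miracle-Sol\'e, Correlation functions and boundary conditions in the Ising ferromagnet, J. Stat. Phys. {\bf 17} (1977), 245--262.

\bibitem{newman} C.~M.~Newman, Gaussian correlation inequalities for ferromagnets, Z. Wahrsch. Verw. Gebiete {\bf 33} (1975), 75--93.

\bibitem{nickel} B.~Nickel, On the singularity structure of the 2D Ising model susceptibility, J. Phys. A {\bf 32} (1999), 3889--3906; Addendum, {\bf 33} (2000), 1693--1711.

\bibitem{OP} E.~Olivieri and P.~Picco, Cluster expansion for $d$-dimensional lattice systems and finite-volume factorization properties, J. Stat. Phys. {\bf 59} (1990), 221--256.

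\bibitem{onsager} L.~Onsager, Crystal statistics I, Phys. Rev. {\bf 65} (1944), 117--149.

\bibitem{ott} S.~Ott, Weak mixing and analyticity of the pressure in the Ising model, Commun. Math. Phys. {\bf 377} (2020), 675--696.

\bibitem{palmer} J.~Palmer, {\it Planar Ising Correlations}, Birkh\"auser, 2007.

\bibitem{PT} J.~Palmer and C.~A.~Tracy, Two-dimensional Ising correlations: convergence of the scaling limit, Adv. Appl. Math. {\bf 2} (1981), 329--388.

\bibitem{TW} C.~A.~Tracy and H.~Widom, On the diagonal susceptibility of the 2D Ising model, arXiv:1307.5913.

\bibitem{widom} B.~Widom, Equation of state in the neighborhood of the critical point, J. Chem. Phys. {\bf 43} (1965), 3898--3905.

\end{thebibliography}
\end{document}
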